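\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\er}{\hfill$\Diamond$}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}

\title{A classification of Lagrangian pinwheels in del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Lagrangian pinwheel is the vanishing cycle of a Wahl singularity; the simplest one is a Lagrangian $\mathbb{RP}^2$. Evans and Smith showed that the pinwheels in the complex projective plane are indexed by Markov numbers. Later work of Shevchishin--Smirnov and Adaloglou--Hauber found that in other rational surfaces the answer depends on the symplectic form, and computed it for special families of pinwheels.

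We determine the types and homology classes of all pinwheels, for every symplectic form on every del Pezzo surface. They correspond exactly to the exceptional vector bundles that are slope stable with respect to the class of the symplectic form. We also show that the polarizations for which an exceptional bundle is stable form the ample cone of a degeneration of the surface.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

For coprime integers $0<q<p$, the \textbf{Wahl singularity} of type $(p,q)$ is the cyclic quotient singularity $\frac1{p^2}(1,pq-1)$. The Milnor fiber of its $\mathbb Q$-Gorenstein smoothing is the rational homology ball
\[
B_{p,q}=\{xy=z^p+1\}/\mu_p,
\]
where $\mu_p$ acts on $\C^3$ with weights $(1,-1,q)$. Its skeleton $L_{p,q}$ is a Lagrangian disk whose boundary wraps $p$ times around a circle. A \textbf{$(p,q)$-pinwheel} in a symplectic four-manifold $(X,\omega)$ is the image of $L_{p,q}$ under a symplectic embedding of a neighborhood of it. The types $(p,q)$ and $(p,p-q)$ are the same. The \textbf{class} of a pinwheel is the image of $H_2(L_{p,q};\Z/p)\cong\Z/p$ in $H_2(X;\Z/p)$.

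The problem is to decide which pinwheels a given manifold contains. Evans and Smith \cite{ES} solved it for $\CP^2$, where $p$ must be a Markov number. Lagrangian $\mathbb{RP}^2$s in blowups of $\CP^2$ were studied by Borman, Li, and Wu \cite{BLW}, and by Shevchishin and Smirnov \cite{SS}, who found triangle inequalities between the sizes of the blowups. Adaloglou and Hauber \cite{AH} solved the problem for certain pinwheels of type $(p,1)$ in Hirzebruch surfaces, answering a question of Kronheimer. On the algebraic side, Urz\'ua and Z\'u\~niga \cite{UZ} characterized the Wahl singularities of del Pezzo degenerations. This constructs many pinwheels for monotone forms; see also Schmitz \cite{Sch}. As far as we know, the problem has remained open for pinwheels of general type $(p,q)$ already in $S^2\times S^2$ and in the one-point blowup of $\CP^2$.

Throughout, $X$ is a del Pezzo surface with canonical class $K$, and $\Lambda=H^2(X;\Z)\cong H_2(X;\Z)$. Every symplectic form on $S^2\times S^2$, or on a blowup of $\CP^2$ at up to eight points, is diffeomorphic to a K\"ahler form on such a surface (see \cite{LL,Sal}). We therefore lose nothing by considering only K\"ahler forms.

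A vector bundle $E$ on $X$ is \textbf{exceptional} if $\Hom(E,E)=\C$ and $\Ext^i(E,E)=0$ for $i>0$. Its \textbf{slope} is $\nu(E)=c_1(E)/\operatorname{rank}E$. Given a real ample class $\alpha$, we call $E$ \textbf{$\alpha$-stable} if $\alpha\cdot\nu(A)<\alpha\cdot\nu(E)$ for all nonzero subsheaves $A$ of smaller rank. Let $\Stab(E)\subset\Amp(X)$ be the set of such $\alpha$. Our first main result solves the problem for all del Pezzo surfaces.

\begin{thm}\label{thm:main}
Let $\omega$ be a K\"ahler form on a del Pezzo surface $X$. Then $(X,\omega)$ contains a $(p,q)$-pinwheel with class $\xi$ if and only if $X$ carries an $[\omega]$-stable exceptional bundle $E$ of rank $p$ such that
\[
K\cdot c_1(E)\equiv\pm q\pmod p
\]
and $c_1(E)$ generates $\xi$ modulo $p$.
\end{thm}

The ranks of the exceptional bundles on $\CP^2$ are the Markov numbers \cite{Rud}, so in that case we recover the theorem of Evans and Smith for a single pinwheel.

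Hacking \cite{Hac} associated an exceptional bundle to a degeneration with a Wahl singularity, and proved that it is stable for each polarization of the degeneration. Our second main result is a sharp converse.

\begin{thm}\label{thm:alg}
Let $E$ be an exceptional bundle of rank at least two on $X$. There is a surface $Y$ with $-K_Y$ ample and a single Wahl singularity, whose smoothing is deformation equivalent to $X$, such that
\[
\Stab(E)=\Amp(Y).
\]
Consequently, the K\"ahler classes on $X$ admitting a pinwheel of given type and class form either the empty set or the interior of a convex rational polyhedral cone. In the second case they include the monotone class $-K$.
\end{thm}

\begin{example}
For Hirzebruch surfaces, Coskun and Huizenga \cite{CH} compute the exceptional bundles and their stability intervals by induction on the rank. Theorem \ref{thm:main} turns their tables into statements such as the following.

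Consider $S^2\times S^2$ with factors of areas $1$ and $\lambda\geq1$. It contains an $(11,5)$-pinwheel if and only if $\lambda<7/4$, and a $(17,3)$-pinwheel if and only if $\lambda<9/8$. The surface $H_b=\CP^2(1)\#\overline{\CP}{}^2(b)$ contains an $(11,2)$-pinwheel if and only if $3/10<b<2/3$. \er
\end{example}

\begin{remark}
Our approach has a parallel in the classification of infinite staircases for $H_b$ completed by Magill, Pires, and Weiler \cite{MPW}, following \cite{MMW}. There an ellipsoid is traded for blowups read off from a continued fraction, and the obstructions are exceptional classes. The decisive ones are the perfect classes, which meet the chain of exceptional spheres just once (see \cite{MS}), and these are generated from seeds by mutation.

A perfect class with center $a/r$ and degree coordinates $(d,m)$ satisfies
\[
3d-m=a+r,\qquad d^2-m^2=ar-1.
\]
By \eqref{eq:RR} below, these equations give $\chi(V,\Oo)=0$ for a numerically exceptional class $V$ with rank $r$ and $c_1(V)=dL-mE_0$. The mutation rule for perfect classes then becomes the mutation rule for exceptional pairs. So the center of the ellipsoid behaves like the bundle $\Oo$.

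In our setting the center is replaced by a Wahl point and $\Oo$ by a bundle of rank $p$. We borrow the notion of a perfect class from \cite{MPW}, but none of its theorems. \er
\end{remark}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:alg}}

We first introduce the objects that connect pinwheels to bundles. We then state three results about them, and deduce the main theorems.

The local class group of a Wahl point $P$ of type $(p,q)$ is $\Z/p^2$, and we call $p$ the \textbf{index} of $P$. The images $B,B'$ of the two coordinate axes are the \textbf{branches} at $P$; their classes are $1$ and $pq-1$. The \textbf{residue} $\res_P(W)\in\Z/p$ of a Weil divisor $W$ is its local class modulo $p$, so the branches have residues $\pm1$. We regard a smooth point as having index one. We write $\Cl_0(Y)$ for the group of divisor classes all of whose residues vanish. A \textbf{unit divisor at $P$} has residue $\pm1$ at $P$ and residue zero elsewhere.

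A \textbf{Wahl surface} is a projective rational surface $Y$ with only Wahl singularities and with $-K_Y$ big, together with an isometry $N^1(Y)_\R\cong\Lambda_\R$ that takes $K_Y$ to $K$ and $\Cl_0(Y)$ onto $\Lambda$. We use this isometry without comment.

Suppose that $Y$ has just one singular point. Let $S$ be its minimal resolution, and let $C=C_1+\dots+C_\ell$ be the exceptional chain. We call $Y$ a \textbf{model} if
\begin{itemize}
\item there is a smooth rational curve $G\subset S$ such that $C+G$ is an anticanonical cycle, and
\item no $(-2)$-curve in $S$ is disjoint from $C+G$.
\end{itemize}
The \textbf{type} of a model is that of its singular point. Its \textbf{class} is the subgroup of $\Lambda/p\Lambda$ generated by $pW$, where $W$ is any unit divisor at that point.

The following three results are proved in Sections \ref{s:perfect}, \ref{s:model}, and \ref{s:wall}, respectively.

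\begin{thm}\label{thm:pin}
The manifold $(X,\omega)$ contains a $(p,q)$-pinwheel with class $\xi$ if and only if $[\omega]$ is ample on some model of type $(p,q)$ and class $\xi$.
\end{thm}

\begin{thm}\label{thm:model}
For every exceptional bundle $E$ of rank $p\geq2$ on $X$, there is a model whose singular point has index $p$ and on which $\nu(E)$ is the class of a unit divisor.
\end{thm}

\begin{thm}\label{thm:wall}
Let $W$ be a unit divisor at the singular point of a model $Y$ of type $(p,q)$. Then $X$ carries a unique exceptional bundle $E$ of rank $p$ and slope $W$. It satisfies $K\cdot c_1(E)\equiv\pm q\pmod p$ and $\Stab(E)=\Amp(Y)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a pinwheel, Theorem \ref{thm:pin} provides a model of the same type and class on which $[\omega]$ is ample. Theorem \ref{thm:wall} then provides the bundle.

Conversely, given $E$, take the model $Y$ of Theorem \ref{thm:model}. Its class is generated by $c_1(E)$. By Theorem \ref{thm:wall}, its type is $(p,q)$ and $[\omega]\in\Amp(Y)$. Theorem \ref{thm:pin} now provides the pinwheel.
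\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
The equality of cones follows from Theorems \ref{thm:model} and \ref{thm:wall}. By Lemma \ref{lem:neg}, the class $-K_Y$ is ample and the cone is rational polyhedral. The smoothing of $Y$ is a rational surface with lattice $\Lambda$ (see Section \ref{ss:wahl}), so it is deformation equivalent to $X$.

Since $q$ is a unit modulo $p$, the conditions in Theorem \ref{thm:main} determine $c_1(E)$ modulo $p$ up to sign. Hence they determine $E$ up to dualizing and tensoring with line bundles, and these operations preserve $\Stab(E)$.
\end{proof}

\subsection{Future directions}

We classify the types and classes of pinwheels, and not their Hamiltonian isotopy classes. Uniqueness up to isotopy is known in $\CP^2$ by \cite{ABEHS}.

We also treat only one pinwheel at a time. In $\CP^2$, disjoint pinwheels belong to a common Markov triple \cite{ES}. In general we expect disjoint pinwheels to correspond to suitable exceptional collections of stable bundles.

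Finally, both directions of our proof use $K^2\geq1$, and we do not know the answer for nine or more blowups.

\subsection{Outline of the paper}

Section \ref{s:review} reviews exceptional bundles and Wahl surfaces, and puts Hacking's construction in the form that we need. Section \ref{s:perfect} contains all of the symplectic topology. In Section \ref{s:model} we build a model from a bundle, using a toric surface that is constructed by mutation in Appendix \ref{app}. In Section \ref{s:wall} we show that the perfect class defining a wall of $\Amp(Y)$ destabilizes $E$.

\section{Which bundles does a Wahl surface produce?}\label{s:review}

\subsection{Review of exceptional bundles}

We use the following facts. The first two are due to Gorodentsev \cite{Gor} and Kuleshov--Orlov \cite{KO}; for the third see \cite{GKP}.
\begin{itemize}
\item[(E1)] An exceptional bundle $E$ on $X$ is $(-K)$-stable and is determined by its rank and first Chern class. Its rank is coprime to $K\cdot c_1(E)$.
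\item[(E2)] Up to shift, an exceptional object of $D^b(X)$ is either a vector bundle or a line bundle on a $(-1)$-curve. Each one belongs to a full exceptional collection. Any two full exceptional collections are related by mutations and shifts.
\item[(E3)] The set $\Stab(E)$ is open and convex.
\end{itemize}
If $E$ and $F$ are exceptional of ranks $r$ and $s$, and $A=\nu(F)-\nu(E)$, then Riemann--Roch reads
\begin{equation}\label{eq:RR}
\chi(E,F)=\frac{rs}{2}\left(\frac1{r^2}+\frac1{s^2}+A^2-K\cdot A\right).
\end{equation}

The next lemma lets us ignore the choice of complex structure.

\begin{lemma}\label{lem:transfer}
Let $X'$ be a smooth projective rational surface with an isometry $H^2(X';\Z)\cong\Lambda$ that preserves the canonical class. Let $\alpha$ be a rational ample class on $X'$, and let $E'$ be an $\alpha$-stable exceptional bundle on $X'$. Then $\alpha$ is ample on $X$, and $X$ carries an $\alpha$-stable exceptional bundle with the rank and slope of $E'$.
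\end{lemma}

\begin{proof}
Since $K^2\geq1$, a general deformation of $X'$ is del Pezzo. Exceptional bundles deform with the surface, and ampleness and stability are open conditions. We may therefore assume that $X'$ is del Pezzo.

The del Pezzo surfaces equipped with such an isometry form an irreducible family, and they all have the same ample cone. By (E2) they have the same classes of exceptional bundles. Let $E$ be the bundle on $X$ in the class of $E'$. On a dense open subset of the family the corresponding bundle is $\alpha$-stable, and hence stable along the whole segment from $-K$ to $\alpha$.

Suppose that $E$ is not $\alpha$-stable, and let $\beta$ be the first point of this segment outside $\Stab(E)$. There is an exact sequence
\[
0\to E_1\to E\to E_2\to0
\]
of nonzero torsion-free $\beta$-semistable sheaves with the same $\beta$-slope. As $K\cdot\beta<0$, Serre duality gives $\Ext^2(E,E_1)=\Ext^2(E_2,E_2)=0$. Thus both maps
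\[
0=\Ext^1(E,E)\to\Ext^1(E,E_2)\to\Ext^1(E_1,E_2)
\]
are surjective, and $\Ext^1(E_1,E_2)=0$. So the subsheaf $E_1$ deforms over an open subset of the family. This contradicts $\beta$-stability on the general member.
\end{proof}

\subsection{Review of Wahl surfaces}\label{ss:wahl}

Let $Y$ be a projective rational surface with only Wahl singularities and with $-K_Y$ big. By \cite[Proposition 3.1]{HP} there are no local-to-global obstructions to deforming $Y$. Any chosen set of singular points can therefore be smoothed by a $\mathbb Q$-Gorenstein deformation that keeps the others. The resulting surface $Y_t$ is again rational with big anticanonical class.

The Milnor fiber has $H_2(B_{p,q})=0$ and $H_1(B_{p,q})=\Z/p$. Hence specialization gives an exact sequence
\begin{equation}\label{eq:spec}
0\to H_2(Y_t)\to H_2(Y)=\Cl(Y)\xrightarrow{\ \res\ }\bigoplus_{P\text{ smoothed}}\Z/p_P .
\end{equation}
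The first map preserves intersection numbers and canonical classes. If all points are smoothed, then $H_1(Y_t)=0$ and the last map is onto. It follows that unit divisors exist, that $\Cl_0(Y)$ is a unimodular lattice, and that a partial smoothing of a Wahl surface is a Wahl surface.

At a point of type $(p,q)$ we have $B\cdot B'=1/p^2$ and $K_Y\sim-B-B'$ locally. These give $K_Y\cdot B\equiv q/p$ modulo $\Z$. Consequently a unit divisor $W$ at that point satisfies
\begin{equation}\label{eq:q}
K_Y\cdot pW\equiv\pm q\pmod p.
\end{equation}
Conversely, a divisor that satisfies \eqref{eq:q} and has no other residues is a unit divisor.

We use \cite[Theorem 1.1]{Hac} in the following form. Suppose that $Y$ has a single singular point, of type $(p,q)$, and take a one-parameter $\mathbb Q$-Gorenstein smoothing. Its general fiber carries an exceptional bundle $F$ of rank $p$, with $\nu(F)\in\Cl(Y)$ and $K\cdot c_1(F)\equiv\pm q\pmod p$. This bundle is slope stable with respect to every line bundle on the total space that is ample on the fibers.

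\begin{prop}\label{prop:hacking}
Let $Y$ be a Wahl surface, and let $W$ be a unit divisor at a point $P$ of index $p\geq1$. Then $X$ carries a unique exceptional bundle $F$ of rank $p$ and slope $W$, and $\Amp(Y)\subset\Stab(F)$.
\end{prop}

\begin{proof}
Uniqueness is part of (E1). By convexity it is then enough to treat one rational class $\alpha\in\Amp(Y)$ at a time. Since $H^2(\Oo_Y)=0$, a multiple of $\alpha$ extends to an ample line bundle on any small deformation of $Y$. If $p=1$, then $W\in\Lambda$ and we take the corresponding line bundle.

Otherwise, smooth all singular points except $P$. The divisor class $W$ survives by \eqref{eq:spec}. Now smooth $P$ and apply Hacking's theorem. By \eqref{eq:q}, the slope of the resulting bundle is a unit divisor, so it is $\pm W$ modulo $\Lambda$. After dualizing and tensoring with a line bundle, it is $W$. Lemma \ref{lem:transfer} transfers this bundle to $X$.
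\end{proof}

\section{Only perfect classes obstruct a pinwheel}\label{s:perfect}

In this section we prove Theorem \ref{thm:pin}. We pass between pinwheels and chains of spheres by symplectic rational blowup and blowdown \cite{Sym,Kho,Eva}, as is done in \cite{BLW,SS,AH}.

A \textbf{Wahl chain} in a symplectic four-manifold is a chain $C=C_1+\dots+C_\ell$ of embedded symplectic spheres, meeting positively and transversely, with the self-intersections of the minimal resolution of a Wahl singularity. We call an exceptional class $e$ \textbf{perfect} if $e\cdot C_i\geq0$ for all $i$ and $e\cdot C=1$.

\subsection{Proof of Theorem \ref{thm:pin}}

The proof uses the following two results, which we establish in Section \ref{ss:aux}.

\begin{prop}\label{prop:complete}
Let $C$ be a Wahl chain in a rational symplectic four-manifold $(M,\eta)$. Let $\overline K$ be the projection of $K_M$ to the orthogonal complement of the classes $C_i$. Suppose that
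\[
\overline K{}^2\geq1\quad\text{and}\quad[\eta]\cdot(2K_M+C)<0.
\]
Then $(M,\eta,C)$ is deformation equivalent to a K\"ahler surface $S$ with a holomorphic chain $C$, such that $C+G$ is an anticanonical cycle for some smooth rational curve $G$, and no $(-2)$-curve is disjoint from $C+G$.
\end{prop}

\begin{lemma}\label{lem:neg}
On a model $Y$, every curve of negative self-intersection is the image of a $(-1)$-curve in $S$ that is either disjoint from $C$ or perfect. Moreover, $-K_Y$ is ample and the nef cone of $Y$ is rational polyhedral.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:pin}]
Suppose that $L\subset(X,\omega)$ is a $(p,q)$-pinwheel. Rational blowup replaces a neighborhood of $L$ by a neighborhood of a Wahl chain $C$, whose spheres may have arbitrarily small areas. Call the result $(M,\eta)$.

The orthogonal complement of the $C_i$ in $H^2(M;\R)$ is $\Lambda_\R$. We have $\overline K=K$ and
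\[
[\eta]=[\omega]-\sum_i\varepsilon_iC_i .
\]
The $\varepsilon_i$ are positive, because the $C_i$ have positive area and the chain is negative definite. They are as small as we like. Since $K\cdot[\omega]<0$, we may assume that $K_M\cdot[\eta]<0$ and $(2K_M+C)\cdot[\eta]<0$. The first inequality, together with $b_1(M)=0$, shows that $M$ is rational \cite{Liu,OO}.

Take $S$ from Proposition \ref{prop:complete}, and contract $C$ to obtain $Y$. Then
\[
\Cl(Y)=H_2(M,C)=H_2(X,L),
\]
and the residue is the boundary map to $H_1(L)=\Z/p$. Hence $\Cl_0(Y)=\Lambda$. The class $-K_Y$ is represented by the image of $G$ and has positive square, so it is big. Thus $Y$ is a model of type $(p,q)$.

A unit divisor $W$ is a relative cycle whose boundary generates $H_1(L)$. The class $pW\in\Lambda$ is represented by $p$ copies of this cycle, closed up with the disk of $L$. Modulo $p$ only the disk remains, so $Y$ and $L$ have the same class.

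It remains to see that $[\omega]$ is ample on $Y$. We have $[\omega]^2>0$ and $-K_Y\cdot[\omega]>0$. By the Hodge index theorem, $[\omega]$ is positive on all curves of nonnegative square. Any other curve comes from a $(-1)$-curve $\Gamma\subset S$, by Lemma \ref{lem:neg}. Exceptional classes are preserved by symplectic deformation, so $[\eta]\cdot\Gamma>0$. Therefore
\[
[\omega]\cdot\Gamma=[\eta]\cdot\Gamma+\sum_i\varepsilon_i\,C_i\cdot\Gamma>0.
\]
The cone of curves of $Y$ is generated by finitely many curves, so $[\omega]$ is ample.

Conversely, suppose that $[\omega]$ is ample on a model $Y$. For suitable small $\varepsilon_i>0$, the class $[\omega]-\sum\varepsilon_iC_i$ is K\"ahler on $S$. The rational blowdown $(X',\omega')$ of $S$ along $C$ contains a pinwheel of the type of $Y$. As above, $H_2(X')=\Cl_0(Y)=\Lambda$, and this pinwheel has the class of $Y$. Under this identification $[\omega']=[\omega]$ and $K_{X'}=K$, so $X'$ is rational.

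The identification of lattices is induced by a diffeomorphism $X'\to X$, by Wall \cite{Wal}. Two cohomologous symplectic forms on a rational surface differ by a diffeomorphism acting trivially on homology (see \cite{LL,Sal}). We obtain the required pinwheel in $(X,\omega)$.
\end{proof}

\subsection{Auxiliary results}\label{ss:aux}

A Wahl chain of length $\ell$ satisfies
\[
K_M^2=\overline K{}^2-\ell,\qquad K_M\cdot C=\ell+1,\qquad C^2=-\ell-3.
\]
Hence the class $G=-K_M-C$ satisfies
\begin{equation}\label{eq:G}
G^2=\overline K{}^2-1,\qquad K_M\cdot G=-\overline K{}^2-1.
\end{equation}
By adjunction, $G\cdot C_i$ is two minus the number of neighbors of $C_i$ in the chain.

\begin{proof}[Proof of Proposition \ref{prop:complete}]
We use the following standard consequence of wall crossing and Taubes' theorem (see \cite{LL}). Suppose that a class $A$ in a rational symplectic four-manifold satisfies
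\[
A^2-K_M\cdot A\geq0\quad\text{and}\quad[\eta]\cdot(K_M-A)<0.
\]
Then its Seiberg--Witten invariant is nonzero. In particular, for each compatible $J$, it is a possibly empty sum of classes of $J$-holomorphic curves. By \eqref{eq:G} and our hypotheses, this applies to $A=G$.

\medskip
\noindent\textbf{Claim:} Every exceptional class $e$ satisfies $e\cdot C\leq1$, or equivalently $e\cdot G\geq0$.

\medskip
Suppose that $e\cdot C\geq2$. Choose $J$ such that $e$ is represented by an embedded $J$-holomorphic sphere. Since $G\cdot e<0$, this sphere is a component of any representative of $G$. We have $G\neq e$ because $G^2\geq0$, and so $[\eta]\cdot(G-e)>0$.

On the other hand, the class $A=e-G=K_M+C+e$ satisfies
\[
A^2-K_M\cdot A=2\,e\cdot C-4\geq0,\qquad [\eta]\cdot(K_M-A)=-[\eta]\cdot(C+e)<0.
\]
Hence $[\eta]\cdot(e-G)\geq0$. This contradiction proves the claim.

\medskip
McDuff and Opshtein \cite[Theorem 1.2.7]{MO} prove the following. Consider a class of genus zero with nonzero Gromov invariant, which is primitive if its square is zero. If it meets all exceptional classes and all the $C_i$ nonnegatively, then it has an embedded $J$-holomorphic representative for some tame $J$ making the $C_i$ holomorphic.

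The class $G$ has genus zero by \eqref{eq:G}. If $G^2=0$, then $K_M\cdot G=-2$, and $G$ is primitive because $K_M$ is characteristic. So $G$ is represented by an embedded symplectic sphere. After a small perturbation it meets $C$ positively and transversely. Then $C+G$ is a cycle of symplectic spheres in the class $-K_M$.

Li and Mak \cite{LM} show that every such pair is symplectically deformation equivalent to a K\"ahler surface with a holomorphic anticanonical cycle. By \cite[Proposition 4.1]{GHK}, a further deformation of the holomorphic pair removes all $(-2)$-curves disjoint from the cycle.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:neg}]
The strict transform $\Gamma\subset S$ of a negative curve is negative. It is not $G$, because $G^2\geq0$ by \eqref{eq:G}. Hence $K_S\cdot\Gamma=-(C+G)\cdot\Gamma\leq0$. By adjunction and the definition of a model, $\Gamma$ is a $(-1)$-curve with $(C+G)\cdot\Gamma=1$. This proves the first statement.

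The pullback of $K_Y$ is $K_S+\sum d_iC_i$ with $0\leq d_i<1$, so it is negative on $\Gamma$. Since $-K_Y$ is effective and has positive square, it is also positive on curves of nonnegative square. So $-K_Y$ is ample, and the cone theorem finishes the proof.
\end{proof}

\section{Every exceptional bundle has a model}\label{s:model}

\subsection{Proof of Theorem \ref{thm:model}}

Let $(E_1,\dots,E_n)$ be a full exceptional collection of vector bundles on $X$. Extend it by setting $E_{i+n}=E_i(-K)$, and write
\[
r_i=\operatorname{rank}E_i,\qquad \nu_i=\nu(E_i),\qquad A_i=\nu_{i+1}-\nu_i .
\]
The following result is due to Perling \cite{Per}. We include a proof in Appendix \ref{app}, because we need the precise correspondence of divisors.

\begin{prop}\label{prop:toric}
There is a projective toric surface $T$, with boundary curves $D_1,\dots,D_n$ in cyclic order, such that $P_i=D_{i-1}\cap D_i$ is a smooth or Wahl point of index $r_i$. The assignment $D_i\mapsto A_i$ defines an isometry $N^1(T)_\R\cong\Lambda_\R$ that takes $K_T$ to $K$.
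\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:model}]
By (E2), the bundle $E$ belongs to a full exceptional collection. Suppose that this collection contains a torsion sheaf. Then some torsion member is adjacent to a bundle $F$. Their Euler pairing is $\pm\operatorname{rank}F$, so mutating the torsion member past $F$ produces an object of nonzero rank, and keeps all other members. After repeating this and rotating the collection, we have a full collection of bundles with $E_1=E$. Let $T$ be its toric surface.

Consider a class $x=\sum a_i[E_i]\in K_0(X)$, of rank $\rho=\sum a_ir_i$. Then
\[
c_1(x)-\rho\,\nu_1=\sum_{j=1}^{n}s_jA_j,\qquad\text{where } s_j=\sum_{i>j}a_ir_i .
\]
Reading indices cyclically, the residue of $\sum s_jD_j$ at $P_j$ is $\pm(s_{j-1}-s_j)$ modulo $r_j$. This is zero for $j\neq1$, and it is $\pm\rho$ for $j=1$.

Every element of $\Lambda$ is the first Chern class of some $x$ with $\rho=0$. Hence $\Lambda\subset\Cl_0(T)$. Both lattices are unimodular, so they are equal, and $T$ is a Wahl surface. Taking $x=[\Oo_X]$ shows that $\nu(E)$ is the class of a unit divisor at $P_1$.

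Now smooth all singular points other than $P_1$. By \eqref{eq:spec}, the result is a Wahl surface $Y'$ on which $\nu(E)$ is still the class of a unit divisor. Give its minimal resolution a K\"ahler form whose class is close to the pullback of an ample class. Then the hypotheses of Proposition \ref{prop:complete} hold. Contracting the chain in the resulting surface $S$ gives a model with the same divisor classes and residues as $Y'$.
\end{proof}

\section{There is no stable class outside the ample cone}\label{s:wall}

In this section we prove Theorem \ref{thm:wall}. Let $Y$ be a model with singular point $P$, and let $W$ be a unit divisor at $P$. Proposition \ref{prop:hacking} and \eqref{eq:q} give the bundle $E$, the congruence, and the inclusion $\Amp(Y)\subset\Stab(E)$.

Suppose for contradiction that the inclusion is strict. Both cones are open and convex, and $\Amp(Y)$ is polyhedral. Hence $\Stab(E)$ contains a point $\alpha_0$ in the relative interior of a facet $\Gamma^\perp$ of the nef cone of $Y$, where $\Gamma$ is an extremal curve. Since $\alpha_0^2>0$, we have $\Gamma^2<0$.

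We will flip $\Gamma$, and use the flipped surface to produce a bundle that destabilizes $E$. This is the step that traces a perfect class back to its seeds: by \cite{HTU}, the flip is computed by running a recursion $x_{k+1}=\delta x_k-x_{k-1}$ backwards. The relation between such flips and mutations of bundles is developed in \cite{TU}. We need only the existence of the flip.

\subsection{Flipping a perfect class}

Because $\alpha_0$ is ample on $X$, the class of $\Gamma$ is not proportional to that of a $(-1)$-curve on $X$. So $\Gamma$ passes through $P$, and by Lemma \ref{lem:neg} its strict transform is a perfect $(-1)$-curve. Contracting it in $S$ leaves a chain. Thus the contraction $f:Y\to Z$ of $\Gamma$ produces a cyclic quotient point $Q\in Z$, and $\alpha_0$ is the pullback of an ample class on $Z$.

Take a one-parameter $\mathbb Q$-Gorenstein smoothing of $Y$, with general fiber $Y_t$. Since $K_Y\cdot\Gamma<0$, the map $f$ extends to an extremal neighborhood of type k1A. By Koll\'ar--Mori \cite{KM}, in the form given in \cite{HTU}, there are two possibilities.
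\begin{itemize}
\item The contraction is divisorial, and it contracts a $(-1)$-curve of $Y_t$ whose class is proportional to $\Gamma$.
\item The contraction is small, and it has a flip. The flipped family is a $\mathbb Q$-Gorenstein smoothing, with the same general fiber, of an extremal P-resolution $Y^+\to Z$. This means that $Y^+$ has only Wahl singularities and a single exceptional curve $\Gamma^+$, with $K_{Y^+}\cdot\Gamma^+>0$.
\end{itemize}
We have already excluded the first. So we obtain $Y^+$, which becomes a Wahl surface through the common smoothing $Y_t$.

The classes $\Gamma$ and $\Gamma^+$ span the same line in $\Lambda_\R$, since both are orthogonal to the classes pulled back from $Z$. They point in opposite directions, as we see by pairing with $K$. Let $\gamma$ be the positive real multiple of $\Gamma$ with $\gamma^2=-1$, and write $\Gamma^+=-g\gamma$ with $g>0$.

In $S$, choose two small disks transverse to the two ends of $C$ at general points. Their images $B,B'\subset Y$ are branches at $P$. The sum of $K_S+C$ and the two disks has degree zero on each $C_i$. It also has degree zero on the strict transform of $\Gamma$, because that curve is perfect.

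It follows that $f(B)+f(B')$ is a log canonical boundary with two branches at $Q$, and is therefore toric in suitable local coordinates. By \cite[Lemma 3.14]{KSB}, the morphism $Y^+\to Z$ is toric in these coordinates. So the strict transforms $B_+,B'_+\subset Y^+$ are disjoint. They meet $\Gamma^+$ at its two torus fixed points $P_1,P_2$, which are the only possible singular points of $Y^+$. Let $p_1\geq1$ be the index of $P_1=B_+\cap\Gamma^+$.

\begin{lemma}\label{lem:numerics}
The numbers
\[
x=B\cdot\gamma,\qquad x'=B'\cdot\gamma,\qquad y=-B_+\cdot\gamma,\qquad y'=-B'_+\cdot\gamma
\]
are positive, and they satisfy
\[
K\cdot\gamma=-(x+x'),\qquad \frac1{p_1^2}=y\,(x+x'+y+y'),\qquad \frac1{p^2}=yy'-xx'.
\]
\end{lemma}

\begin{proof}
Positivity holds because $B,B'$ meet $\Gamma$, and $B_+,B'_+$ meet $\Gamma^+$. The first identity restates $(K_Y+B+B')\cdot\Gamma=0$.

On $Y^+$, the toric relation $(K_{Y^+}+B_++\Gamma^++B'_+)\cdot\Gamma^+=0$ gives $g=x+x'+y+y'$. Since $gy=B_+\cdot\Gamma^+=1/p_1^2$, the second identity follows.

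For the third, we compute the local intersection number of $f(B)$ and $f(B')$ at $Q$ in two ways. On $Y$, the pullback of $f(B)$ is $B+x\gamma$, and its product with $B'$ is $1/p^2+xx'$. On $Y^+$, the pullback is $B_+-y\gamma$, and its product with $B'_+$ is $yy'$.
\end{proof}

We name the branches so that $W$ and $B$ have the same residue at $P$.

\begin{lemma}\label{lem:unit}
The class $W+(x+y)\gamma$ is represented by a unit divisor at $P_1$ on $Y^+$.
\end{lemma}

\begin{proof}
Let $N\subset Y$ and $N^+\subset Y^+$ be the preimages of a small neighborhood of $Q$, and let $N_t\subset Y_t$ be their common smoothing. These three pieces have the same boundary $\partial$, which is a lens space, and the same complement.

Restrict $W$ to $H_2(N,\partial)$ and subtract the class of $B$. The result has residue zero. As in \eqref{eq:spec}, it is the specialization of a class $\zeta\in H_2(N_t,\partial)$. Let $\zeta^+\in H_2(N^+,\partial)$ be the other specialization of $\zeta$. It has residue zero at both $P_1$ and $P_2$.

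The class $B_++\zeta^+$ has the same boundary in $H_1(\partial)$ as $W|_N$. So we can replace $W|_N$ by it, and obtain a class $W^+\in H_2(Y^+)=\Cl(Y^+)$. The residues of $W^+$ are those of $B_+$, so $W^+$ is a unit divisor at $P_1$.

Over $\R$, the relative classes $B$ and $B_+$ equal $-x\gamma$ and $y\gamma$, respectively. Hence $W^+-W=(x+y)\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wall}}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
By Lemma \ref{lem:unit} and Proposition \ref{prop:hacking}, there is an exceptional bundle $F$ of rank $p_1$ on $X$ with
\[
\nu(F)-\nu(E)=(x+y)\gamma\quad\text{and}\quad\Amp(Y^+)\subset\Stab(F).
\]
Formula \eqref{eq:RR} and Lemma \ref{lem:numerics} give
\begin{align*}
\chi(E,F)&=\frac{pp_1}{2}\Big(yy'-xx'+y(x+x'+y+y')-(x+y)^2+(x+y)(x+x')\Big)\\
&=pp_1\,y\,(x'+y')>0.
\end{align*}

Now set $\alpha=\alpha_0+\varepsilon\gamma$, with $\varepsilon>0$ small. This class is ample on $Y^+$, because $\gamma$ is a positive multiple of $-\Gamma^+$. It also lies in the open set $\Stab(E)$. Thus $E$ and $F$ are both $\alpha$-stable, and
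\[
\alpha\cdot K<\alpha\cdot\big(\nu(F)-\nu(E)\big)=-\varepsilon(x+y)<0 .
\]
The inequality on the right gives $\Hom(E,F)=0$. The one on the left gives $\Ext^2(E,F)=\Hom(F,E(K))^*=0$. Hence $\chi(E,F)\leq0$, which is a contradiction.
\end{proof}

\begin{example}
Let $E$ be the pullback of $T\CP^2$ to the one-point blowup of $\CP^2$, with line class $L$ and exceptional class $E_0$. The model $Y$ is the blowup of $\mathbb P(1,1,4)$ at a smooth point, and $\Gamma=\frac12L-E_0$ is the strict transform of the ruling through that point. The flip is the Hirzebruch surface $\mathbb F_3$.

Here $x=x'=1/(2\sqrt3)$ and $y=y'=1/\sqrt3$, so $F$ is a line bundle with $\chi(E,F)=1$. We recover the known fact that $H_b$ contains a Lagrangian $\mathbb{RP}^2$ exactly when $b<1/2$. \er
\end{example}

\appendix

\section{Proof of Proposition \ref{prop:toric}}\label{app}

For $0<j-i<n$ we have $\chi(E_j,E_i)=0$. By \eqref{eq:RR}, this says that
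\[
(\nu_j-\nu_i)^2+K\cdot(\nu_j-\nu_i)=-\frac1{r_i^2}-\frac1{r_j^2}.
\]
Taking differences of these identities, we find that
\begin{equation}\label{eq:gram}
A_i^2=-K\cdot A_i-\frac1{r_i^2}-\frac1{r_{i+1}^2},\qquad A_{i-1}\cdot A_i=\frac1{r_i^2},
\end{equation}
and that $A_i\cdot A_j=0$ when $i$ and $j$ are distinct and not adjacent modulo $n$. The classes $A_1,\dots,A_n$ span $\Lambda_\R$, and their sum is $-K$.

Set $w_i=(r_i,-K\cdot c_1(E_i))\in\Z^2$. This vector is primitive by (E1). On such vectors, left mutation through $E_i$ acts by
\[
\tau_i(v)=v-\det(w_i,v)\,w_i .
\]
Mutating $E_{i+n}$ through $E_{i+n-1},\dots,E_{i+1}$ gives $E_i[2]$. Hence $\Pi=\tau_i\cdots\tau_{i+n-1}$ takes $w_{i+n}$ to $w_i$, and so it conjugates $\tau_{i+n}$ to $\tau_i$. It follows that $\Pi$ does not depend on $i$, and that $\Pi(r,d)=(r,d-rK^2)$.

Let $u_0=(0,1)$, which is fixed by $\Pi$, and put $u_i=\tau_1\cdots\tau_i(u_0)$. These vectors are primitive, and they are periodic with period $n$. We have $\tau_i^{\pm1}(u_0)=u_0\mp r_iw_i$. Therefore $u_{i-1}-u_i$ is $r_i$ times a primitive vector, and
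\begin{equation}\label{eq:dets}
\det(u_{i-1},u_i)=r_i^2,\qquad \det(u_{i-1},u_{i+1})=r_i^2+r_{i+1}^2-r_ir_{i+1}\det(w_i,w_{i+1}).
\end{equation}
So the segment from $u_{i-1}$ to $u_i$ has lattice length $r_i$ and lattice height $r_i$. The cone over it defines a smooth or Wahl point of index $r_i$.

The toric formulas for the intersection numbers of the divisors $D_i$ attached to the rays $u_i$ are
\[
D_{i-1}\cdot D_i=\frac1{r_i^2},\qquad D_i^2=-\frac{\det(u_{i-1},u_{i+1})}{r_i^2r_{i+1}^2}.
\]
Since $\det(w_i,w_{i+1})=-r_ir_{i+1}K\cdot A_i$, equations \eqref{eq:gram} and \eqref{eq:dets} show that these are the intersection numbers of the $A_i$.

We must check that the $u_i$ wind only once around the origin. Let $w$ be their winding number. For a cyclic sequence of $n$ vectors with consecutive determinants equal to one, we have
\[
\Big(\sum D_i\Big)^2+n=12w
\]
(see \cite{PRV}). Resolving a Wahl cone by a chain of length $\ell$ lowers the first term by $\ell$ and raises the second by $\ell$. So the formula also holds for the $u_i$, and $12w=K^2+n=12$.

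Thus the $u_i$ define a projective toric surface $T$. The $D_i$ and the $A_i$ have the same Gram matrix, and each family spans a nondegenerate space. Hence $D_i\mapsto A_i$ is an isometry, and it takes $K_T=-\sum D_i$ to $K$. \qed

\end{document}
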